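\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\EQ}[1]{\left\langle #1\right\rangle}
\newcommand{\ton}{\xrightarrow[n\to\infty]{}}

\begin{document}

\title{Random $k$-SAT up to the condensation threshold: number of solutions
and Belief Propagation marginals}
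\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Monasson and Zecchina predicted in 1996 the exponential growth rate of the
number of solutions of a random $k$-SAT formula. For all large $k$, their
formula is proved here at every clause density below
$2^k\log 2-\frac32\log 2-o_k(1)$, and it is shown to fail above
$2^k\log 2-\frac32\log 2+o_k(1)$. Below this threshold and at every
temperature, including zero, the model is replica symmetric and Belief
Propagation computes its marginals. The proof carries over to $k$-SAT the
mean-square correlation recursion used by Hachem for the
Sherrington--Kirkpatrick model with a variance profile. The high temperature
hypothesis is replaced with a bound on the overlap, which is propagated from
one clause to the next.
\end{abstract}

\section{Model, problem and the results}

Let $\Sigma_n=\{-1,+1\}^n$. A literal is a pair
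$\ell=(i,\xi)\in[n]\times\{-1,+1\}$, and it is true under $\sigma\in\Sigma_n$
when $\sigma_i=\xi$. A clause $c$ is a tuple of literals. It is violated when
all of them are false, and $v_c(\sigma)$ is the indicator of this event. A
random clause has independent uniform literals. The random $k$-SAT formula
$\Phi(n,m)$ consists of $m$ independent random clauses of length $k$.

Let $H(\sigma)$ be the number of violated clauses. For $\beta\in(0,\infty]$,
put $\lambda=1-e^{-\beta}$ and define
\[
Z=\sum_{\sigma\in\Sigma_n}\prod_c\bigl(1-\lambda v_c(\sigma)\bigr)
 =\sum_{\sigma\in\Sigma_n}e^{-\beta H(\sigma)},\qquad
\mu(\sigma)=\frac{e^{-\beta H(\sigma)}}{Z}.
\]
Averages over independent samples from $\mu$ are written $\EQ{\cdot}$. When
$\beta=\infty$, $Z$ is the number of solutions and $\mu$ is the uniform
distribution on them (on $\Sigma_n$ if there are none). Set
\[
\alpha_k=2^k\log 2-\tfrac32\log 2 .
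\]
We fix $\eps\in(0,1)$ and work in the following regime.

\begin{assumption}\label{ass}
The integer $k$ is larger than a constant $k_0(\eps)$, and
$m=\lfloor\alpha n\rfloor$ with $0<\alpha<\alpha_k-\eps$.
\end{assumption}

With probability bounded away from zero, no clause repeats a variable. Our
theorems therefore also hold for clauses drawn on $k$ distinct variables.

We address two problems. The first is to find the limit of $n^{-1}\log Z$.
The second is to prove that $\mu$ is \emph{replica symmetric}, meaning that
any fixed number of spins are asymptotically independent, and to approximate
the vector $\EQ{\sigma}$ by message passing. \\

A formula for the limit was proposed by Monasson and Zecchina \cite{mz}.
Krzakala \emph{et al.}~\cite{kmrsz} predicted that it holds up to a
condensation threshold equal to $\alpha_k+o_k(1)$. For comparison, the
satisfiability threshold is $2^k\log 2-\frac12(1+\log 2)+o_k(1)$
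\cite{cp16,dss}. Interpolation shows that the formula is an upper bound
\cite{fl,pt}. Equality is known for $k=2$ \cite{2sat}. For $k\geq3$, it was
proved at high temperature or low density in \cite{tal-sat,ms}, and at
$\beta=\infty$ up to the Gibbs uniqueness threshold of the underlying random
tree in \cite{uniq}. The largest range in which we know replica symmetry to
have been proved at $\beta=\infty$ is $\alpha\leq2^k/\mathrm{poly}(k)$, due to
Chen \emph{et al.}~\cite{clwyy}.

The closest work is that of Coja-Oghlan, M\"uller and Ravelomanana
\cite{cmr}. They show at positive temperature that Belief Propagation
approximates the partition function \emph{if} replica symmetry holds, and they
deduce that replica symmetry fails at low temperature near the satisfiability
threshold. They leave open whether it holds below $\alpha_k$. The condensation
transition has been located in variants of the model with more symmetry
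\cite{cz,bc,ssz}, by second moment arguments. In the present model, the
fluctuations of the literal degrees defeat the plain second moment method
\cite{ap}. Finally, the variational formula of \cite{oai} for diluted models
of even arity is an infimum over hierarchies of all depths. The question here
is where the simplest such ansatz is exact. \\

To state the formula, write for a real vector $x$ of any length
\[
Q(x_j)=\frac1{1+e^{x_j}},\qquad
\Lambda(x)=-\log\Bigl(1-\lambda\prod_jQ(x_j)\Bigr).
\]
Given a law $\pi$ on $\RR$, consider the following independent objects: a
Poisson variable $D$ with mean $k\alpha$, uniform signs $\xi_1,\xi_2,\dots$,
vectors $x_1,x_2,\ldots\sim\pi^{\otimes(k-1)}$, and a vector
$x_0\sim\pi^{\otimes k}$. Let $\cT\pi$ be the law of
$\sum_{a=1}^D\xi_a\Lambda(x_a)$. Let $\cP$ be the set of symmetric laws with
second moment at most $k^{-3}$.

\begin{lemma}\label{lm-fix}
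For large $k$, $\alpha\leq2^k$ and $\beta\in(0,\infty]$, the map $\cT$ sends
$\cP$ into itself and is a contraction for the Wasserstein distance $W_2$. Its
unique fixed point $\pi_\star\in\cP$ has second moment at most $64k2^{-k}$.
\end{lemma}

The proof is in Appendix~\ref{prf-fix}. With $\pi=\pi_\star$, the
Monasson--Zecchina value is
\[
\cB(\alpha,\beta)=\EE\log\Bigl(\sum_{\xi=\pm1}
 \exp\Bigl(-\sum_{1\leq a\leq D:\ \xi_a=\xi}\Lambda(x_a)\Bigr)\Bigr)
 +\alpha(k-1)\,\EE\Lambda(x_0).
\]

\begin{theorem}\label{th-F}
Under Assumption~\ref{ass}, for every $\beta\in(0,\infty]$,
\[
\frac1n\log Z\ton\cB(\alpha,\beta)\quad\text{in probability.}
\]
\end{theorem}

The range of densities cannot be enlarged by more than $2\eps$.

\begin{theorem}\label{th-fail}
There is $c(\eps)>0$ such that for $k\geq k_0(\eps)$, $\beta=\infty$,
$\alpha_k+\eps\leq\alpha\leq2^k\log 2$ and $m=\lfloor\alpha n\rfloor$,
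\[
\PP\Bigl[\frac1n\log Z\leq\cB(\alpha,\infty)-c(\eps)2^{-k}\Bigr]\ton1 .
\]
\end{theorem}

\begin{corollary}[the condensation threshold]
The first density at which the number of solutions departs from the
Monasson--Zecchina formula is $2^k\log 2-\frac32\log 2+o_k(1)$.
\end{corollary}

We turn to the marginals. Write $i\in a$ for an occurrence of the variable $i$
in the clause $a$, and $\xi_{ia}$ for its sign; repeated occurrences are
treated as distinct. Belief Propagation (BP) starts from
$h^0_i=x^0_{i\to a}=0$ and iterates
\[
h_i^{r+1}=\sum_{b\ni i}\xi_{ib}\,
 \Lambda\bigl((x^r_{j\to b})_{j\in b\setminus i}\bigr),\qquad
x^{r+1}_{i\to a}=\xi_{ia}\sum_{b\ni i,\ b\neq a}\xi_{ib}\,
 \Lambda\bigl((x^r_{j\to b})_{j\in b\setminus i}\bigr).
\]

\begin{theorem}\label{th-bp}
Let Assumption~\ref{ass} hold and let $\beta\in(0,\infty]$. For every fixed
$t$ and every $u\in\{-1,+1\}^t$,
\begin{equation}\label{rs}
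\EE\Bigl|\mu(\sigma_1=u_1,\dots,\sigma_t=u_t)
 -\prod_{i=1}^t\mu(\sigma_i=u_i)\Bigr|\ton0 .
\end{equation}
Moreover,
\[
\lim_{r\to\infty}\limsup_n\ \EE\,\frac1n\sum_{i=1}^n
 \bigl(\EQ{\sigma_i}-\tanh(h_i^r/2)\bigr)^2=0 .
\]
\end{theorem}

\section{Proofs}

We take $k$ large in terms of $\eps$, and then $n$ large in terms of $k$ and
$\eps$. The letter $C$ stands for absolute constants, and $o(1)$ refers to
$n\to\infty$. An event has \emph{overwhelming} probability if it fails with
probability at most $\exp(-n^{c})$ for some absolute $c>0$. We set
\[
p=2^{-k},\qquad \delta=k^{-3},\qquad \gamma=p/k,\qquad
\kappa=(1+2\delta)/4 .
\]
Until further notice, $\beta$ is finite, but it may depend on $n$. Let
$F(n,m)=\EE\log Z$ for the formula $\Phi(n,m)$, and let
$\varphi(\alpha)=\log 2+\alpha\log(1-\lambda p)$, so that
$\EE Z=e^{n\varphi(m/n)}$. The overlap is
$R_{12}=n^{-1}\sum_i\sigma^1_i\sigma^2_i$.

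A clause of length $k-1$ is called \emph{short}. The formula $\Phi(n,m,s)$ is
$\Phi(n,m)$ together with $s$ independent random short clauses. For a given
formula, a literal $\ell$ and a further clause $c$, define
\begin{gather*}
x(\ell)=\log\frac{\mu(\ell\text{ true})}{\mu(\ell\text{ false})},\qquad
x(c)=(x(\ell))_{\ell\in c},\qquad
\Delta(c)=-\log\EQ{1-\lambda v_c},\\
b(\ell)=-\log\mu(\ell\text{ true}),\qquad b(c)=\min_{\ell\in c}b(\ell).
\end{gather*}
Adding $c$ to the formula lowers $\log Z$ by $\Delta(c)$. A clause is
satisfied as soon as one of its literals is true, so
\begin{equation}\label{cost}
\Delta(c)\leq\min(\beta,b(c)),\qquad \Lambda(x(c))\leq b(c).
\end{equation}
A literal is \emph{biased} if $\mu(\ell\text{ true})<1/4$. By Markov's
inequality,
\begin{equation}\label{biased}
\frac1n\sum_i\EQ{\sigma_i}^2\leq2\delta\quad\Longrightarrow\quad
\text{at most a fraction $4\delta$ of the $2n$ literals are biased.}
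\end{equation}

A variable, or a literal on it, is \emph{clean} if the variable is in no short
clause and occurs at most once in each clause. Let $D$ be the number of
clauses of $\Phi(n,m,s)$ that contain the last variable $y$. Condition on $y$
being clean and on $D=d$. Deleting $y$ and its clauses leaves a \emph{cavity
formula} distributed as $\Phi(n-1,m-d,s)$. The deleted clauses are described
by the signs $\xi_1,\dots,\xi_d$ of $y$, which are uniform, and by random
short clauses $c_1,\dots,c_d$ on the other variables. All these objects are
independent. Marking the cavity formula with a prime, we have
\begin{equation}\label{cav}
\frac Z{Z'}=\EQ{W_+}'+\EQ{W_-}',\qquad
\mu(\sigma_y=\pm1)=\frac{\EQ{W_\pm}'}{\EQ{W_+}'+\EQ{W_-}'},\qquad
W_\pm=\prod_{a:\ \xi_a=\mp1}(1-\lambda v_{c_a}).
\end{equation}
Given $\sigma_y=\pm1$, the other spins follow the Gibbs measure of the cavity
formula with the clauses $\{c_a:\xi_a=\mp1\}$ added.

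\paragraph*{Outline of the argument.}
Hachem \cite{hac}, building on Adhikari \emph{et al.}~\cite{abvy}, bounds the
mean square of the influence of a spin by averaging over the couplings of this
spin. The result is a sum of the same quantities in a system where the spin
has been fixed. At high temperature this recursion contracts, and the free
energy and a message passing approximation of the magnetization follow. We use
the same mechanism, with the signs $\xi_a$ in place of the Gaussian couplings.

Two changes are needed. First, there is no high temperature to make the
recursion contract. The gain comes from the fact that a random clause is
violated with probability close to $2^{-k}$, and this requires the marginals
to be nearly unbiased. Section~\ref{sec-ind} obtains this by induction on $m$:
a large free energy forces a small overlap, and a small overlap keeps the free
energy large when the next clause is added. Second, near-violated clauses
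produce small denominators. Section~\ref{sec-rs} absorbs them by measuring
influences in Hellinger distance.

Several tools are borrowed. Combining an a priori overlap bound with the
cavity method goes back to Talagrand's work on the $p$-spin model
\cite{tal-p}. The analysis of the planted formula follows \cite{ac,cz}. The
entropy argument in Proposition~\ref{pr-rs} is the pinning lemma of
\cite{mon,ckpz}. Contraction of the distributional recursion near the uniform
message appears in \cite{dss,cmr}. The free energy is computed by the scheme
of \cite{ass}.

\subsection{The overlap and the bias of the literals}\label{sec-ind}

Call a formula on $n$ variables \emph{tame} if
$\mu^{\otimes2}(|R_{12}|>\delta)\leq e^{-\gamma n/6}$. A tame formula has
$n^{-1}\sum_i\EQ{\sigma_i}^2=\EQ{R_{12}}\leq2\delta$, so \eqref{biased}
applies to it. The next lemma, proved in Appendix~\ref{prf-tame}, is where the
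value of $\alpha_k$ enters.

\begin{lemma}\label{lm-tame}
Let $m\leq(\alpha_k-\eps/2)n$, $\beta\leq2n^{1/3}$ and $s\leq\sqrt n$. If
$F(n,m)\geq n(\varphi(m/n)-\gamma)$, then $\Phi(n,m,s)$ is tame with
overwhelming probability.
\end{lemma}

\begin{proposition}\label{pr-ind}
Let $L=\lfloor n^{1/8}\rfloor$. For large $n$, the following hold uniformly in
$m\leq(\alpha_k-\eps)n$, $\beta\leq n^{1/3}$ and $s\leq L$.
\begin{itemize}
\item[(i)] $F(n,m)\geq n\varphi(m/n)-mp^2/k^2$.
\item[(ii)] $\Phi(n,m,s)$ is tame with overwhelming probability.
\item[(iii)] Let $\ell$ be a uniform literal and $c$ a random clause of length
$k-1$ or $k$, both independent of $\Phi(n,m,s)$. Then
$\EE[b(\ell)^5;\ \ell\text{ clean}]\leq2^{6k}$ and $\EE b(c)^5\leq7$.
\end{itemize}
\end{proposition}

\begin{proof}
Statement (i) is an equality for $m=0$. Assuming (i) for all $m'\leq m$, we
prove (ii) and (iii) for $m$, and then (i) for $m+1$. All error terms below
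are uniform in $m$, $\beta$ and $s$. For $0\leq j\leq L$, let $\cF_j$ be the
family of random formulas $\Phi(n-j,m',s)$ with $m'\leq m$ and $s\leq(j+1)L$.

\emph{Step 1: tameness.} In $\Phi(n,m')$, replace each clause that contains
one of the last $j$ variables with a random clause on the first $n-j$. Each
replacement changes $\log Z$ by at most $\beta$, so
\[
F(n-j,m')\geq F(n,m')-j\log 2-\beta km'j/n=F(n,m')-o(n).
\]
The deficit $m'p^2/k^2$ in (i) is at most $\gamma n/k$. Hence
Lemma~\ref{lm-tame} applies with $n-j$ variables, and every member of every
$\cF_j$ is tame with overwhelming probability. This includes (ii).

\emph{Step 2: moments.} Let $A_j$ be the maximum of
$\EE[b(\ell)^5;\ \ell\text{ clean}]$ over $\cF_j$. We always have
$b(\ell)\leq\log 2+\beta(m+s)\leq n^2$, so $A_j\leq n^{10}$. The number of
clauses that repeat a variable is binomial with bounded mean. Thus, with
overwhelming probability, at most $\sqrt n$ variables are not clean.

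Let $c$ be a random clause of length $k-1$ or $k$, independent of a member of
$\cF_j$. If some literal of $c$ is not biased, then $b(c)\leq\log4$. If all
are biased, we bound $b(c)$ by $b(\ell)$ for a clean $\ell\in c$. The case
where $c$ has no clean literal contributes at most
$n^{10}(2n^{-1/2})^{k-1}+o(1)=o(1)$. Given the formula, the literals of $c$
are independent, so Step~1 and \eqref{biased} give
\begin{equation}\label{allbiased}
\begin{aligned}
\EE[b(c)^5;\ \text{all literals of $c$ biased}]
 &\leq k(4\delta)^{k-2}A_j+o(1),\\
\EE b(c)^5&\leq6+k(4\delta)^{k-2}A_j .
\end{aligned}
\end{equation}

Now take a member of $\cF_j$ with $j<L$. By symmetry we may take
$\ell=(y,+1)$. If $y$ is clean, then \eqref{cav} gives
$b(\ell)\leq\log 2-\log\EQ{W_+}'$. Add the clauses of $W_+$ to the cavity
formula one at a time. This writes $-\log\EQ{W_+}'$ as a sum of at most $D$
terms $\Delta(c_a)$. Conditionally on $D=d\leq L$ and on the signs, each term
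is computed in a member of $\cF_{j+1}$ that is independent of $c_a$.

The variable $D$ is binomial with mean at most $k2^k$. So $D\leq L$ with
overwhelming probability, and $\EE(D+1)^5\leq C(k2^k)^5$. By H\"older's
inequality, \eqref{cost} and \eqref{allbiased},
\[
A_j\leq C(k2^k)^5\bigl(6+k(4\delta)^{k-2}A_{j+1}\bigr)+o(1)
 \leq2^{6k-2}+\tfrac12A_{j+1},
\]
where we used $\delta=k^{-3}$. Therefore
$A_0\leq2^{6k-1}+2^{-L}n^{10}\leq2^{6k}$. For $j=0$, the first line of
\eqref{allbiased} is then at most $p^3$, and (iii) follows.

\emph{Step 3: the next clause.} We have $F(n,m)-F(n,m+1)=\EE\Delta(c)$ for a
random clause $c$ of length $k$. Put $X=\EQ{v_c}$. If $X>3/4$, then all
literals of $c$ are biased and $\Delta(c)\leq b(c)\leq b(c)^5$. This case
contributes at most $p^3$. If $X\leq3/4$, then
$\Delta(c)\leq\lambda X+\lambda^2X^2/2+2X^3$. Averaging over $c$ alone gives
\[
\EE_cX=p,\qquad \EE_cX^2=p^2\EQ{(1+R_{12})^k},\qquad
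\EE_cX^3=p^3\EQ{(1+R_{12}+R_{13}+R_{23})^k}.
\]
By tameness,
\[
\EE\Delta(c)\leq\lambda p+\frac{\lambda^2p^2}2
 +\frac{p^2}2\bigl((1+\delta)^k-1\bigr)+Cp^3
 \leq-\log(1-\lambda p)+\frac{p^2}{k^2}.
\]
This proves (i) for $m+1$.
\end{proof}

The fifth moment bound gives access to zero temperature.

\begin{corollary}\label{cor-zero}
For $\Phi(n,m)$ with $m\leq(\alpha_k-\eps)n$ and $1\leq\beta\leq n^{1/3}$, we
have $\EE\EQ H\leq Cm\beta^{-5}$. For $\beta=n^{1/4}$, writing $Z_\infty$ and
$\mu_\infty$ for the zero temperature objects, $Z_\infty/Z\to1$ and
$\|\mu-\mu_\infty\|_{\rm TV}\to0$ in probability.
\end{corollary}

\begin{proof}
Let $c$ be the last clause, and compute $X$ and $\Delta(c)$ in the formula
without it. The Gibbs probability that $c$ is violated in the full formula is
$Xe^{\Delta(c)-\beta}$. By \eqref{cost} and Proposition~\ref{pr-ind}(iii), its
mean is at most $e^{-\beta/2}+\PP[b(c)>\beta/2]\leq C\beta^{-5}$. For
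$\beta=n^{1/4}$ we get $\EE\EQ H\to0$. Finally,
$Z_\infty/Z=\mu(H=0)\geq1-\EQ H$, and $\mu_\infty$ is $\mu$ conditioned on
$H=0$.
\end{proof}

\subsection{Adapting the recursion of \cite{hac} to random $k$-SAT}
\label{sec-rs}

Fix $\alpha$ as in Assumption~\ref{ass} and $\beta\in(0,\infty]$. An
\emph{admissible sequence} is a sequence $\Phi(n,m_n,s)$, taken at finite
inverse temperatures $\beta_n$, such that $s$ is fixed, $m_n/n\to\alpha$,
$\beta_n\to\beta$ and $\beta_n=O(n^{1/4})$. Proposition~\ref{pr-ind} applies to
such sequences. They remain admissible when one removes a variable and a fixed
number of clauses, or adds a fixed number of short clauses. In this subsection,
$\lambda$ stands for $\lambda_n=1-e^{-\beta_n}$.

Fix $t$, and let $\nu$ be the law of $u=(\sigma_1,\dots,\sigma_t)$ under
$\mu$. Let $\nu_{i,\pm}$ be its law given $\sigma_i=\pm1$. We measure the
influence of $\sigma_i$ on $u$ by
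\[
B_{t,i}=\bigl\|\sqrt{\nu_{i,+}}-\sqrt{\nu_{i,-}}\bigr\|^2\in[0,2],
\qquad B_t=\frac1n\sum_{i=1}^nB_{t,i},
\]
where $\|\cdot\|$ is the Euclidean norm on $\RR^{\{-1,+1\}^t}$. By the
Cauchy--Schwarz inequality, $B_{t,i}$ is nondecreasing in $t$. For a literal
$\ell$, put $\eta_\ell(u)=\mu(\ell\text{ true}\mid u)$.

The following deterministic lemma describes the effect of one short clause on
$\nu$, in the idealized case where its literals are independent given $u$.

\begin{lemma}\label{lm-one}
Let $\mu$ have full support, and assume that
$n^{-1}\sum_i\EQ{\sigma_i\mid u}^2\leq2\delta$ for every $u$. For a short
clause $c$, let
\[
f_c=1-\lambda\prod_{\ell\in c}(1-\eta_\ell),\qquad
\tilde\nu_c=f_c\,\nu/\nu(f_c).
\]
Then, for a random $c$, we have
$\EE_c\|\sqrt{\tilde\nu_c}-\sqrt\nu\|^2\leq3^{-k}B_t$.
\end{lemma}

\begin{proof}
Variances are taken under $\nu$. For $f\geq0$, put
$z=\nu(\sqrt f)/\sqrt{\nu(f)}\in[0,1]$. Then
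$\|\sqrt{f\nu/\nu(f)}-\sqrt\nu\|^2=2(1-z)$ and $\Var(\sqrt f)/\nu(f)=1-z^2$,
whence
\begin{equation}\label{hel}
\frac{\Var\sqrt f}{\nu(f)}\leq\Bigl\|\sqrt{f\nu/\nu(f)}-\sqrt\nu\Bigr\|^2
 \leq\frac{2\Var\sqrt f}{\nu(f)} .
\end{equation}
Apply the first inequality to $f=\eta_\ell$ with $\ell=(i,\pm1)$. The tilted
law is $\nu_{i,\pm}$, and $\nu$ is a mixture of $\nu_{i,+}$ and $\nu_{i,-}$.
The squared Hellinger distance is convex, so
\begin{equation}\label{single}
\frac{\Var\sqrt{\eta_\ell}}{\nu(\eta_\ell)}\leq B_{t,i},\qquad
\Var\eta_\ell\leq4\Var\sqrt{\eta_\ell}\leq4B_{t,i}.
\end{equation}
We now bound $2\Var(\sqrt{f_c})/\nu(f_c)$, using that $f_c\geq\eta_\ell$ for
each $\ell\in c$.

Suppose first that some literal of $c$ is not biased. Then $\nu(f_c)\geq1/4$.
Since $\Var\sqrt{f_c}\leq\Var(f_c)/\nu(f_c)$, the quantity to bound is at most
$32\Var\prod_{\ell\in c}(1-\eta_\ell)$. For a uniform literal $\ell$ and each
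$u$, the hypothesis gives $\EE_\ell(1-\eta_\ell(u))^2\leq\kappa$. Telescoping
the product and using the independence of the literals, we get for all $u,u'$
\[
\EE_c\Bigl(\prod_{\ell\in c}(1-\eta_\ell(u))
 -\prod_{\ell\in c}(1-\eta_\ell(u'))\Bigr)^2
 \leq k^2\kappa^{k-2}\,\EE_\ell\bigl(\eta_\ell(u)-\eta_\ell(u')\bigr)^2 .
\]
Integrate against $\nu\otimes\nu$ and use \eqref{single}. The first case
contributes at most $128k^2\kappa^{k-2}B_t$.

Suppose next that all literals of $c$ are biased. The map
$z\mapsto(1-\lambda\prod_j(1-z_j^2))^{1/2}$ on $[0,1]^{k-1}$ is at least
$z_j$ for each $j$. Its partial derivatives are therefore bounded by $1$. It
follows that
\[
\frac{2\Var\sqrt{f_c}}{\nu(f_c)}
 \leq2k\sum_{\ell\in c}\frac{\Var\sqrt{\eta_\ell}}{\nu(\eta_\ell)}
 \leq2k\sum_{(i,\xi)\in c}B_{t,i}.
\]
By Jensen's inequality, \eqref{biased} applies. For each term of the sum, the
other $k-2$ literals are all biased with probability at most
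$(4\delta)^{k-2}$. The second case thus contributes at most
$2k^2(4\delta)^{k-2}B_t$. For large $k$, the two contributions add up to at
most $3^{-k}B_t$.
\end{proof}

\begin{proposition}\label{pr-rs}
Along every admissible sequence, $\EE B_t\to0$ for all $t$, and \eqref{rs}
holds.
\end{proposition}

\begin{proof}
Let $B^\star\leq2$ be the supremum of $\limsup_n\EE B_t$ over all $t$ and all
admissible sequences.

\emph{Step 1: adding a short clause.} Take an admissible sequence and an
independent random short clause $c$. After $c$ is added, the law of $u$ is
$\nu_c=g_c\nu/\nu(g_c)$, where $g_c(u)=1-\lambda\EQ{v_c\mid u}$. We claim that
\begin{equation}\label{claim}
\limsup_n\frac1T\sum_{t=T+1}^{2T}\EE\bigl\|\sqrt{\nu_c}-\sqrt\nu\bigr\|^2
 \leq2\cdot3^{-k}B^\star+\zeta_T,
\end{equation}
where $\zeta_T\to0$ as $T\to\infty$, and $\zeta_T$ depends only on $k$ and
$T$.

Let $N$ be the number of clauses that meet $[t]$. Every $u$ has
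$\nu(u)\geq2^{-t}e^{-\beta_nN}$, which exceeds $e^{-\sqrt n}$ with probability
$1-o(1)$. If the formula is also tame, then
\[
\frac1n\sum_i\EQ{\sigma_i\mid u}^2
 \leq\delta+\frac{\mu^{\otimes2}(|R_{12}|>\delta)}{\nu(u)^2}\leq2\delta
 \quad\text{for all }u.
\]
So Lemma~\ref{lm-one} gives
$\limsup_n\EE\|\sqrt{\tilde\nu_c}-\sqrt\nu\|^2\leq3^{-k}B^\star$.

It remains to compare $\nu_c$ with $\tilde\nu_c$. Since
$\nu(g_c)=e^{-\Delta(c)}$,
\[
\bigl\|\sqrt{\nu_c}-\sqrt{\tilde\nu_c}\bigr\|^2\leq\|\nu_c-\tilde\nu_c\|_1
 \leq\min\bigl(2,\ 2e^{\Delta(c)}\nu(|g_c-f_c|)\bigr).
\]
By Proposition~\ref{pr-ind}(iii), for any $K>0$ the mean of the right side is
at most $14K^{-5}+2e^K\EE\nu(|g_c-f_c|)$.

Let $e_t\in[0,\log 2]$ be the conditional entropy of $\sigma_{t+1}$ given
$\sigma_1,\dots,\sigma_t$ under $\mu$, averaged over the formula. The law of
the formula is invariant under permutations of the variables, so $e_t$ is
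nonincreasing. Consider $k-1$ distinct spins outside $[t]$. The mean relative
entropy between their law given $u$ and the product of its marginals is
\[
(k-1)e_t-\sum_{j=0}^{k-2}e_{t+j}\leq k(e_t-e_{t+k}).
\]
The sum of the right side over $T<t\leq2T$ is at most $k^2\log 2$. With
probability $1-o(1)$, the variables of $c$ are distinct and lie outside
$[2T]$. Pinsker's inequality then shows that the average over $t$ of
$\EE\nu(|g_c-f_c|)$ is at most $k/\sqrt T+o(1)$. The choice
$K=\frac14\log T$, $T\geq2$, proves \eqref{claim}.

\emph{Step 2: the recursion.} By symmetry, $\EE B_t=\EE B_{t,y}+o(1)$ for the
last variable $y$, which is clean with probability $1-o(1)$. Condition on this
event and on $D=d$. For $\xi\in\{-1,+1\}^d$, let $G(\xi)$ be the square root
of the law of $u$ in the cavity formula with the clauses $\{c_a:\xi_a=-1\}$
added. Then $B_{t,y}=\|G(\xi)-G(-\xi)\|^2$. Expanding $G$ in the Walsh basis,
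we obtain
\begin{align*}
\EE_\xi\|G(\xi)-G(-\xi)\|^2&=4\sum_{|S|\text{ odd}}\|\widehat G(S)\|^2
 \leq4\sum_S|S|\,\|\widehat G(S)\|^2\\
 &=\sum_{a=1}^d\EE_\xi
 \bigl\|G(\xi)|_{\xi_a=-1}-G(\xi)|_{\xi_a=+1}\bigr\|^2 .
\end{align*}
Given the other signs, the $a$-th term is $\|\sqrt{\nu_{c_a}}-\sqrt\nu\|^2$
for a formula $\Phi(n-1,m_n-d,s+s')$ with $s'<d$, independent of $c_a$. These
formulas form admissible sequences, so \eqref{claim} applies to each term.

The variable $D$ has bounded moments and converges in law to a Poisson
variable with mean $k\alpha$. By monotonicity in $t$, for all $T\geq t_0$,
\[
\limsup_n\EE B_{t_0}\leq\limsup_n\frac1T\sum_{t=T+1}^{2T}\EE B_t
 \leq k\alpha\bigl(2\cdot3^{-k}B^\star+\zeta_T\bigr).
\]
Letting $T\to\infty$ gives $B^\star\leq2k(2/3)^kB^\star$. Hence $B^\star=0$.

Finally, $\|\nu_{i,+}-\nu_{i,-}\|_{\rm TV}\leq B_{t,i}^{1/2}$. By symmetry,
$\sigma_{t+1}$ is therefore asymptotically independent of
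$(\sigma_1,\dots,\sigma_t)$, and \eqref{rs} follows by induction on $t$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-bp}}

We use the admissible sequence $\beta_n=\beta$ if $\beta<\infty$, and
$\beta_n=n^{1/4}$ if $\beta=\infty$. By Corollary~\ref{cor-zero}, it suffices
to prove the theorem along this sequence. Thus \eqref{rs} is given by
Proposition~\ref{pr-rs}. From now on $s=0$, and $\Lambda$, $\cT$ and BP are
defined with the limiting value $\lambda=1-e^{-\beta}$.

\begin{lemma}\label{lm-cav}
Take an admissible sequence. Let $c_1,\dots,c_d$ be independent random short
clauses, or let $d=1$ and let $c_1$ be a random clause of length $k$. Then
\[
\log\Bigl\langle\prod_{a=1}^d(1-\lambda_nv_{c_a})\Bigr\rangle
 +\sum_{a=1}^d\Lambda(x(c_a))\ton0\quad\text{in }L^2 .
\]
Both terms have $L^5$ norm at most $2d$, uniformly in $d\leq n^{1/8}$.
\end{lemma}

\begin{proof}
Add the clauses one at a time. The $L^5$ bounds then follow from \eqref{cost}
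and Proposition~\ref{pr-ind}(iii). By \eqref{rs}, the bracket differs from
$\exp(-\sum_a\Lambda(x(c_a)))$ by a quantity that tends to zero in
probability. The $L^5$ bounds keep both away from zero in probability, so
their logarithms are also close in probability. The same bounds upgrade this
to $L^2$.
\end{proof}

Let $h_i=x((i,+1))$, so that $\EQ{\sigma_i}=\tanh(h_i/2)$. Define
\[
E_r=\sup\ \limsup_n\ \EE(h_y-h_y^r)^2,
\]
the supremum being over admissible sequences with $s=0$. The event that $y$ is
not clean has probability $O(1/n)$, and $|h_y|\leq\beta_nD$. This event
therefore contributes $o(1)$ to $\EE h_y^2$, and Proposition~\ref{pr-ind}(iii)
shows that $E_0<\infty$.

We use the standard local convergence of $\Phi(n,m_n)$ to a Poisson
Galton--Watson tree. For fixed $r$, the neighborhood of depth $r+1$ of $y$ is
a tree with probability $1-o(1)$, and the empirical law of $(h_i^r)_i$
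converges weakly in probability to the $r$-th iterate of $\cT$ started from
the Dirac mass at $0$. This iterate belongs to $\cP$. Since
$\Lambda(x)\leq\log 2+|x_1|$, the quantity $|h_i^r|$ is at most the size of
the computation tree of $i$, whose moments are bounded in $n$. Events of
probability $o(1)$ are thus negligible below.

For $\ell=(i,\xi)$, let $x^r(\ell)=\xi h_i^r$, with BP run on the cavity
formula. From \eqref{cav}, Lemma~\ref{lm-cav} and the definition of BP,
\[
h_y-h_y^{r+1}=\sum_{a=1}^D\xi_a
 \bigl[\Lambda(x(c_a))-\Lambda(x^r(c_a))\bigr]+o(1)\quad\text{in }L^2 ,
\]
where $x(c_a)$ also refers to the cavity formula. Given that formula and $D$,
the summands are independent and centered. For a uniform literal, $x(\ell)$
and $x^r(\ell)$ are symmetric. With probability $1-o(1)$ they both satisfy
$\EE_\ell\tanh^2(\cdot/2)\leq2\delta$, the first by tameness and the second by
local convergence. Inequality \eqref{lip} of Appendix~\ref{prf-fix} now gives
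\[
E_{r+1}\leq k\alpha\cdot k^2\kappa^{k-2}E_r\leq E_r/4 .
\]
So $E_r\to0$. Since $\tanh$ is Lipschitz, the theorem is proved. \qed

\subsection{Proof of Theorem~\ref{th-F}}

By Lemma~\ref{lm-fix} and the convergence $E_r\to0$, the empirical law of
$(h_i)_i$ converges weakly in probability to $\pi_\star$ along every
admissible sequence. For any fixed number of independent uniform literals, the
values $x(\ell)$ therefore converge in law to independent samples of
$\pi_\star$.

Write $\cB(\alpha,\beta)=I+\alpha(k-1)J$, with $J=\EE\Lambda(x_0)$.
Lemma~\ref{lm-cav} shows that along admissible sequences
\begin{equation}\label{addclause}
F(n,m+1)-F(n,m)\ton-J .
\end{equation}
These increments are bounded by $2$ in absolute value. Next, remove the last
variable $y$ from $\Phi(n+1,m)$. This gives
\[
F(n+1,m)=\EE F(n,m-D)+\EE\log(Z/Z').
\]
By \eqref{addclause}, $\EE F(n,m-D)-F(n,m)\to k\alpha J$. We have
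$|\log(Z/Z')|\leq\log 2+\beta_nD$, so the event that $y$ is not clean
contributes $o(1)$ to the last term. By \eqref{cav} and Lemma~\ref{lm-cav},
this term converges to $I$. With $m_n=\lfloor\alpha n\rfloor$, we conclude
that
\[
F(n+1,m_{n+1})-F(n,m_n)=I+k\alpha J-(m_{n+1}-m_n)J+o(1),
\]
where both free energies are taken at $\beta_n$.

If $\beta_n=n^{1/4}$, then passing from $\beta_n$ to $\beta_{n+1}$ changes
$F(n+1,m_{n+1})$ by $o(1)$. Indeed, $\partial_\beta F=-\EE\EQ H$ tends to zero
there by Corollary~\ref{cor-zero}. Summing over $n$, we get in both cases
$F(n,m_n)/n\to I+\alpha(k-1)J$.

Replacing one clause changes $\log Z$ by at most $\beta_n$. The bounded
differences inequality shows that $\log Z-F(n,m_n)$ is of order
$\beta_n\sqrt n=o(n)$. This proves the theorem for finite $\beta$, and
Corollary~\ref{cor-zero} gives the case $\beta=\infty$. \qed

\medskip
Theorem~\ref{th-fail} is proved in Appendix~\ref{prf-fail}. Two comments on
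the scope of the results follow.

\begin{remark}
The argument requires $k$ to be large, and we have not estimated $k_0$. For a
fixed $k$, it leaves undecided a window of width $o_k(1)$ around $\alpha_k$.
In particular, it does not give the exact condensation threshold for that $k$.
\end{remark}

\begin{remark}
No earlier bound on the satisfiability threshold was used.
Corollary~\ref{cor-zero} recovers the lower bound $\alpha_k-o_k(1)$ of
\cite{cp13}. Most of the range in Assumption~\ref{ass} lies above the density
$2^k\log k/k$, where the solutions split into clusters \cite{ac} and no
efficient search algorithm is known. Theorem~\ref{th-bp} computes the
marginals there, but it does not produce a solution.
\end{remark}

\appendix

\section{Proof of Lemma~\ref{lm-fix}}\label{prf-fix}

Since $1-\lambda\prod_iQ(x_i)\geq1-Q(x_j)$ and $Q'=-Q(1-Q)$, we have
$|\partial_j\Lambda(x)|\leq\prod_{i\neq j}Q(x_i)$. Changing one coordinate at
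a time,
\[
|\Lambda(x)-\Lambda(x')|\leq\sum_j|x_j-x'_j|
 \prod_{i<j}Q(x'_i)\prod_{i>j}Q(x_i).
\]
Let $(x_j,x'_j)$, $j\leq k-1$, be i.i.d.\ pairs whose two marginals are
symmetric and satisfy $\EE\tanh^2(\cdot/2)\leq2\delta$. For such a marginal,
$\EE Q^2=(1+\EE\tanh^2(\cdot/2))/4\leq\kappa$. Minkowski's inequality gives
\begin{equation}\label{lip}
\EE\bigl(\Lambda(x)-\Lambda(x')\bigr)^2
 \leq k^2\kappa^{k-2}\,\EE(x_1-x'_1)^2 .
\end{equation}
The terms $\xi_a\Lambda(x_a)$ are independent and centered. Hence, for
$\pi,\pi'\in\cP$,
\[
W_2(\cT\pi,\cT\pi')^2\leq k^32^k\kappa^{k-2}W_2(\pi,\pi')^2
 \leq\tfrac14W_2(\pi,\pi')^2 .
\]
Let $|\pi|$ be the square root of the second moment of $\pi$. The image of the
Dirac mass at $0$ has second moment $k\alpha\Lambda(0)^2\leq16kp$. Therefore
$|\cT\pi|\leq4\sqrt{kp}+|\pi|/2$ on $\cP$. This shows that
$\cT\cP\subset\cP$. The set $\cP$ is complete for $W_2$, so there is a unique
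fixed point, and $|\pi_\star|\leq8\sqrt{kp}$. \qed

\section{Proof of Lemma~\ref{lm-tame}}\label{prf-tame}

Here $\alpha=m/n$ and $\varphi=\varphi(\alpha)$. For the formula $\Phi(n,m)$,
let
\[
Y(\sigma)=\sum_{\tau:\ |\sigma\cdot\tau|>\delta n}e^{-\beta H(\tau)} .
\]
Fix $\sigma$. The planted law $\PP^*$ has density
$e^{-\beta H(\sigma)}/(1-\lambda p)^m$ with respect to $\PP$. The clauses are
i.i.d.\ under $\PP^*$. We shall show that
\begin{equation}\label{planted}
\PP^*\bigl[Y(\sigma)>e^{n(\varphi-2\gamma)}\bigr]\leq e^{-2\gamma n}.
\end{equation}

Assume this for the moment. Let $Z_{\rm bad}$ be the contribution to $Z$ of
those $\sigma$ with $Y(\sigma)>e^{n(\varphi-2\gamma)}$. By \eqref{planted},
$\EE Z_{\rm bad}\leq e^{n(\varphi-2\gamma)}$. Hence
$Z_{\rm bad}\leq e^{n(\varphi-3\gamma/2)}$ with overwhelming probability. The
hypothesis on $F(n,m)$ and the bounded differences inequality give
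$Z\geq e^{n(\varphi-5\gamma/4)}$ with overwhelming probability, because
$\beta\leq2n^{1/3}$. On these two events,
\[
\mu^{\otimes2}(|R_{12}|>\delta)
 \leq\frac{Z_{\rm bad}+e^{n(\varphi-2\gamma)}}Z\leq e^{-\gamma n/5}.
\]
Adding $s$ short clauses multiplies this probability by at most
$e^{2\beta s}=e^{o(n)}$. The lemma follows.

We now prove \eqref{planted}. Let $\Ent$ be the binary entropy function. If
$\tau$ is at Hamming distance $\rho n$ from $\sigma$, then
\[
\EE^*e^{-\beta H(\tau)}=
 \Bigl(\frac{1-2\lambda p+\lambda^2p(1-\rho)^k}{1-\lambda p}\Bigr)^m .
\]
Since $\alpha p\leq\log 2$, all these $\tau$ together contribute at most
$e^{n(\varphi+\psi(\rho))}$ to $\EE^*Y(\sigma)$, where
\[
\psi(\rho)=\Ent(\rho)-\log 2+\lambda^2(1-\rho)^k\log 2+3p .
\]
We have $\psi(\rho)\leq-k^{-7}$ in each of the following cases.
\begin{itemize}
\item If $k^{-3}\leq\rho\leq k^{-1}$, use $\Ent(\rho)\leq\rho(1+3\log k)$ and
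$1-(1-\rho)^k\geq k\rho/2$.
\item If $k^{-1}\leq\rho\leq k^{-1/2}$, use $\Ent(\rho)=o_k(1)$ and
$(1-\rho)^k\leq1/e$.
\item If $\rho\geq k^{-1/2}$ and $|1-2\rho|>\delta$, use
$\Ent(\rho)\leq\log 2-\delta^2/2$ and $(1-\rho)^k\leq e^{-\sqrt k}$.
\item If $\rho\leq k^{-3}$ and $\beta\leq2\log k$, use
$\Ent(\rho)\leq4k^{-3}\log k$ and $1-\lambda^2\geq k^{-2}$.
\end{itemize}
By Markov's inequality, the total contribution of these cases to $Y(\sigma)$
exceeds $\frac12e^{n(\varphi-2\gamma)}$ with probability at most
$e^{-3\gamma n}$.

It remains to treat, for $\beta>2\log k$, the contribution $Y_0$ of the $\tau$
with $\rho\leq k^{-3}$. If $\alpha p\leq\log 2-k^{-2}$, then
$\varphi\geq k^{-2}-p$, and the trivial bound $Y_0\leq e^{n\Ent(k^{-3})}$ is
enough. Assume therefore that $\alpha p>\log 2-k^{-2}$. From
$\alpha\leq\alpha_k-\eps/2$ we get
\begin{equation}\label{phi}
\varphi\geq\log 2-\alpha(p+p^2/2+p^3)\geq p(\log 2+\eps/2-p).
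\end{equation}

Say that a clause is \emph{supported} by the variable $i$ if exactly one of
its $k$ literals is true under $\sigma$, and this literal is on $i$. Let $s_i$
be the number of clauses supported by $i$. If $m$ were replaced with a Poisson
variable of mean $m$, then the $s_i$ would be i.i.d.\ Poisson with mean
\[
\omega=\frac{k\alpha p}{1-\lambda p}\in[\,k\log 2-k^{-1},\ k\,].
\]
That Poisson variable equals $m$ with probability at least $1/(e\sqrt m)$.
Thus, up to a factor $e\sqrt m$, upper bounds on probabilities may be computed
with i.i.d.\ counts.

Condition on which clauses are supported by which variables. Let $\tau$ be
obtained from $\sigma$ by flipping a set $S$ with $|S|\leq k^{-3}n$. A clause
supported by some $i\in S$ is violated by $\tau$, unless one of its other
$k-1$ variables is in $S$. These variables are independent and uniform. The
weight of the clause under $\tau$ thus has conditional mean at most
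$e^{-\beta}+k^{-2}\leq z$, where $z=2k^{-2}$. It follows that
\[
\EE^*[Y_0\mid(s_i)_i]\leq\sum_S\prod_{i\in S}z^{s_i}=e^U,\qquad
U=\sum_{i=1}^n\log(1+z^{s_i}).
\]
For Poisson counts, the terms of $U$ are i.i.d., lie in $[0,1]$, and have mean
at most
\[
e^{-\omega}(\log 2+e^{\omega z}-1)\leq p(\log 2+C/k).
\]
By Chernoff's inequality,
$\PP^*[U>np(\log 2+\eps/4)]\leq e\sqrt m\,e^{-c_1np}$ for some
$c_1=c_1(\eps)>0$. Together with \eqref{phi} and Markov's inequality, this
gives
\[
\PP^*\bigl[Y_0>\tfrac12e^{n(\varphi-2\gamma)}\bigr]
 \leq e\sqrt m\,e^{-c_1np}+2e^{-np(\eps/4-p-2/k)}\leq e^{-3\gamma n},
\]
since $\gamma=p/k$ and $k$ is large. This proves \eqref{planted}. \qed

\section{Proof of Theorem~\ref{th-fail}}\label{prf-fail}

Here $\lambda=1$ and $\varphi=\varphi(\alpha)$. We show that $\cB$ is close to
$\varphi$, whereas $n^{-1}\log Z$ is not. In this appendix, $O(\cdot)$ refers
to $k\to\infty$.

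\emph{The value of $\cB$.} Let $k'\in\{k-1,k\}$, let
$x\sim\pi_\star^{\otimes k'}$, and put $X=\prod_jQ(x_j)$. By symmetry and
Lemma~\ref{lm-fix}, $\EE X=2^{-k'}$ and $\EE X^i=2^{-ik'}(1+O(k^2p))$ for
$i\leq4$. The event $X>3/4$ requires $x_j<-\log3$ for all $j$, and each of
these inequalities has probability $O(kp)$. On this event,
$1\leq\Lambda(x)\leq2\min_j|x_j|$, so $\Lambda(x)^4\leq16x_1^2x_2^2$. Hence
$\EE[\Lambda(x)^4;X>3/4]=O(p^4)$. Expanding the logarithm on $X\leq3/4$, we
obtain
\[
\EE\Lambda(x)=2^{-k'}+\tfrac124^{-k'}+O(k^2p^3),\qquad
\EE\Lambda(x)^2\geq4^{-k'},\qquad \EE\Lambda(x)^4=O(p^4).
\]
Thus $h=\sum_{a=1}^D\xi_a\Lambda(x_a)$ satisfies $\EE h^2\geq4k\alpha p^2$ and
$\EE h^4=O(k^2p^2)$. The first logarithm in the definition of $\cB$ equals
$\log 2-\frac12\sum_{a=1}^D\Lambda(x_a)+\log\cosh(h/2)$. Since
$\log\cosh(h/2)\geq h^2/8-h^4/192$,
\begin{align}
\cB(\alpha,\infty)&\geq\log 2-k\alpha(p+p^2)+\tfrac12k\alpha p^2
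 +\alpha(k-1)(p+\tfrac12p^2)-O(k^3p^2)\nonumber\\
 &=\varphi-O(k^3p^2).\label{Bphi}
\end{align}

\emph{The value of $Z$.} We use the planted law and the counts $s_i$ of
Appendix~\ref{prf-tame}. Now $\omega\leq k\log 2+2kp$, so
$e^{-\omega}\geq p(1-2kp)$. By Chernoff's inequality, outside an event of
probability $e^{-c_2np}$ with $c_2=c_2(\eps)>0$, there is a set $S$ of
$\lceil np(1-\eps/4)\rceil$ variables that support no clause. We choose $S$ as
a function of the counts.

Given the supported clauses, the remaining ones are i.i.d.\ and uniform among
clauses with at least two true literals. Such a clause has all its true
literals on $S$ with probability at most
\[
\frac1{2^k-k-1}\sum_{j\geq2}\binom kjp^j\leq2k^2p^3 .
\]
The number of these clauses exceeds $\eps np/4$ with probability at most
$(8ek^2p/\eps)^{\eps np/4}\leq e^{-\eps np/4}$. For each of them, remove from
$S$ the variable of one true literal. Every clause now has a true literal
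outside $S$, so every subset of $S$ can be flipped. Hence
$Z\geq2^{np(1-\eps/2)}$.

On the other hand, $\alpha\geq\alpha_k+\eps$ implies
$\varphi\leq p(\log 2-\eps+p)$. We conclude that
$\PP^*[Z<e^{n(\varphi+\eps p/2)}]\leq e^{-c_3np}$ for some $c_3=c_3(\eps)>0$.
By the definition of $\PP^*$,
\[
\EE\bigl[Z;\ Z<e^{n(\varphi+\eps p/2)}\bigr]\leq e^{-c_3np}\,\EE Z,
\qquad \EE Z=e^{n\varphi+o(n)} .
\]
Markov's inequality, applied to $Z$ and to this truncation, shows that
$Z\leq e^{n(\varphi-c_3p/2)}$ with probability tending to one. In view of
\eqref{Bphi}, the theorem holds with $c(\eps)=c_3/4$. \qed

\end{document}
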